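\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,amsthm,enumitem,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Hexa}{\mathbb{H}}
\newcommand{\Tri}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Omfp}{\Omega_{\mathrm{fp}}}
\newcommand{\Lper}{\mathsf{Loop}^{\mathrm{per}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\turn}{\operatorname{turn}}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\operatorname{wt}}

\title{Cardy's formula for loops in the complement of dimers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
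We study the loop $O(1)$ model at $x=\infty$ on the hexagonal lattice, that is, the complement of a uniform dimer configuration, with alternating spins assigned to the regions between its curves.
In an equilateral triangle $ABC$ of side $L$ with free boundary conditions, we prove that the first $k$ faces of $AB$ are joined to $BC$ by a path of pluses with probability exactly $k/(L+2)$.
This is Cardy's formula for critical percolation, with no error term.
In the full plane, we prove that the measure of maximal entropy has no bi-infinite path and has infinitely many loops around every face.

Both proofs use the representation of the model by three-edge-colourings with complex weights, in which any of the three colours can serve as the dimers.
In the triangle, changing this colour shows that a Smirnov-type observable satisfies the full discrete Cauchy--Riemann equations, and is therefore exactly affine.
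\end{abstract}

\maketitle

\section{Introduction}

A \emph{fully-packed loop configuration} on the hexagonal lattice is a set of edges in which every vertex has degree two.
Its complement is a perfect matching, or \emph{dimer configuration}, and its curves are the domain walls of a ground state of the Ising antiferromagnet on the triangular lattice.
The uniform measure on such configurations is the loop $O(1)$ model at $x=\infty$.
Kasteleyn's theory gives its local statistics, but does not say which edges lie on a common curve.
The usual tools of percolation theory are also missing: there is neither an FKG inequality nor finite energy, and spin correlations decay only as the inverse square root of the distance~\cite{Ste64}.

Glazman and Rey~\cite{GR24} proved that every non-frozen ergodic Gibbs measure has either infinitely many loops around every face or exactly one bi-infinite path.
They left open which alternative holds, proposed crossing estimates as the next step, and recorded CLE(4) as the expected scaling limit.
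In the present work, we compute crossing probabilities exactly and find those of critical percolation, which correspond to CLE(6).
We also decide the alternative for the measure of maximal entropy.

Let $\Tri=\{n+me^{\pi i/3}\colon n,m\in\Z\}$ be the triangular lattice and let $\Hexa$ be its dual.
We identify the faces of $\Hexa$ with their centres, which are the points of $\Tri$.
Fix an integer $L\ge1$, and let $T$ be the closed triangle with corners
\[
	A=0,\qquad B=L,\qquad C=Le^{\pi i/3},
\]
and with centre $O$.
Let $V$ and $F$ be the sets of vertices and of faces of $\Hexa$ that lie in $T$.
In particular, the faces on the side $AB$ are the integers $0,1,\dots,L$.
Let $E_V$ be the set of edges of $\Hexa$ with an endpoint in $V$, and let $\Omfp(V)$ be the set of all $w\subset E_V$ in which every vertex of $V$ has degree two.

\begin{Def}[Free boundary conditions]
Let $\PP_L$ be the uniform measure on the spin configurations $\sigma\colon F\to\{\pm1\}$ that are constant on no unit triangle of $\Tri$ contained in $T$.
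The edges separating opposite spins form a configuration $w\in\Omfp(V)$.
The map $\sigma\mapsto w$ is onto and two-to-one, so $w$ is uniform on $\Omfp(V)$.
\end{Def}

This is the zero-temperature Ising antiferromagnet on $F$ with the couplings along $\partial T$ halved, so that the energy counts monochromatic unit triangles.
Our main result is the following.

\begin{Thm}\label{thm:cardy}
For every $L\ge1$ and every $x\in\{0,\dots,L\}$,
\[
	\PP_L\big(\text{a path of pluses in $F$ joins $\{0,\dots,x\}$ to the side $BC$}\big)=\frac{x+1}{L+2}.
\]
\end{Thm}

As $L\to\infty$ and $x/L\to t$, the probability tends to $t$.
This is Cardy's formula~\cite{Car92} in Carleson's form.
The marked domains $(T;A,tB,B,C)$ realise every conformal modulus, so at each modulus we obtain a crossing probability that stays away from $0$ and $1$ at all scales.

Theorem~\ref{thm:cardy} is read off from the boundary values of an identity that holds in all of $T$.
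Stop the edges of $w$ at $\partial T$.
Then $w$ consists of loops and of \emph{arcs}, which have both ends on $\partial T$.
An arc $\gamma$ splits $T$ in two parts, and we call the part containing at most one corner its \emph{pocket} $P_\gamma$.
The pocket of a \emph{corner arc} contains a corner; let $u(\gamma)$ be the unit vector pointing from $O$ to this corner.
Any other arc is a \emph{side arc} and has both ends on one side; let $u(\gamma)$ be the outward unit normal to this side.
The pockets containing a face $z\in F$ are nested (Lemma~\ref{lem:pockets}).
If there is at least one, let $P_\gamma$ be the largest.
Define
\[
	X(z):=\begin{cases}
		u(\gamma)&\text{if $\gamma$ is a corner arc, or if $z$ lies in an odd number of pockets,}\\
		0&\text{otherwise,}
	\end{cases}
\]
with $X(z):=0$ when $z$ lies in no pocket.
We view $X(z)$ as a complex number.

\begin{Thm}\label{thm:affine}
For every $L\ge1$ and every $z\in F$,
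\[
	\E_L[X(z)]=\frac{\sqrt3}{L+2}\,(z-O).
\]
\end{Thm}

We turn to the full plane.
Let $\Lper$ be the weak limit of the uniform measures on fully-packed configurations on large tori.
It is the unique translation-invariant measure of maximal entropy (Theorem~\ref{thm:entropy}).
For two faces $f$ and $g$, let $N_{f,g}$ be the number of loops that surround $f$ but not $g$.
Let $h$ be the dimer height function, normalised as in Section~\ref{sec:dimers}.

\begin{Thm}\label{thm:plane}
$\Lper$-almost surely, there is no bi-infinite path and every face is surrounded by infinitely many loops.
Moreover, for any faces $f$ and $g$,
\begin{equation}\label{eq:nesting}
	\E\big[4(N_{f,g}+N_{g,f})-3(N_{f,g}-N_{g,f})^2\big]=\tfrac13\,\E\big[(h(f)-h(g))^2\big].
\end{equation}
For $g=f+n$, both sides equal $\frac{3}{\pi^2}\log n+O(1)$.
In particular, the expected number of loops separating $f$ from $f+n$ is at least $\frac{3}{4\pi^2}\log n-O(1)$.
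\end{Thm}

Cardy's formula was proved by Smirnov~\cite{Smi01} for site percolation on $\Tri$; see also~\cite{KS21}.
Later results include the models of Chayes and Lei~\cite{CL07} and, in a recent preprint, Poisson--Voronoi percolation~\cite{OAI26}.
In these works the dependence has short range and the formula emerges in the limit.
We are not aware of an earlier proof for a model with hard constraints and power-law correlations, or of an exact version at finite size.
Bi-infinite paths have been excluded in the loop $O(n)$ model for $n\in[1,2]$ and $x\in[1/\sqrt2,1]$ through a quenched FKG inequality~\cite{GHZ25}, which is not available at $x=\infty$.
The non-coexistence theorem of~\cite{KK26} does not need FKG, but concerns the half-plane.

Our results agree with the description of the fully-packed model in the physics literature~\cite{BN94,BSY94,KGN96}.
There, it is a superposition of a free field and of the dense $O(n)$ model, which at $n=1$ has the exponents of percolation; see~\cite{ZGD09} for simulations.
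The constant in Theorem~\ref{thm:plane} points the same way.
If one evaluates the left-hand side of~\eqref{eq:nesting} with the nesting statistics of CLE$(\kappa)$ from~\cite{SSW09}, the coefficient of $\log n$ is $3/\pi^2$ for $\kappa=6$ and $4/\pi^2$ for $\kappa=4$.
This comparison is only a consistency check.
We do not prove convergence to CLE(6), nor crossing estimates in other domains or under $\Lper$.
For Gibbs measures of non-zero slope, the alternative of~\cite{GR24} remains open.

\medskip
\noindent\textbf{Our approach and tools.}
Direct the loops and give the weight $e^{\pm\pi i/18}$ to each left or right turn.
A configuration then becomes a proper colouring of the edges with three colours, one of which marks the dimers.
The weight is invariant under the cyclic permutation of the colours.
This representation goes back to Baxter~\cite{Bax70} and Reshetikhin~\cite{Res91}; see also~\cite{KGN96}.
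Our contribution is to use the symmetry to turn a question on the connectivity of one family of loops into a local cancellation for another family.

In the triangle, we write the discrete $\bar\partial$-derivative of $\E_L[X]$ as a partition function with one defective vertex and a cut.
Insertions of this form appear in the theory of quantum group currents~\cite{BF91,IWWZ13}.
When a different colour is taken as the dimers, the defect emits three curves, and the terms cancel in groups of two or three, in the manner of~\cite{DS12,KS21}.
Smirnov's observable for site percolation satisfies only half of the discrete Cauchy--Riemann equations.
Ours satisfies all of them, so no a priori estimate and no passage to the limit is needed.
In the plane, the same symmetry relates the nesting of loops to the dimer height function, whose fluctuations are known.

\section{Notation and the three pictures}\label{sec:notation}

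\subsection{Graph notation}
A vertex of $\Hexa$ is \emph{up} or \emph{down} according to the direction in which its unit triangle points.
The edges of $E_V$ that cross $\partial T$ are the \emph{boundary edges}.
Each of them is perpendicular to $\partial T$, and its endpoint in $V$ is up.
We number the sides $AB$, $BC$, $CA$ by $s=0,1,2$, so that the outward normal to side $s$ has argument $\nu_s:=-\frac\pi2+\frac{2\pi s}3$.
We write $B(R)$ for the ball of radius $R$ around the origin, and set
\[
	\mu:=e^{\pi i/18},\qquad \tau:=\mu^{12}=e^{2\pi i/3},\qquad\text{so that}\quad \mu^{18}=-1,\quad \mu^{-6}=-\tau .
\]

For a directed curve $\gamma$ made of edges of $\Hexa$, let $\turn(\gamma)$ be its number of left turns minus its number of right turns.
A \emph{cut} $\Lambda$ is a directed curve that meets the edges of $\Hexa$ transversally.
Given a cut, $\crs(\gamma)$ is the number of times $\gamma$ crosses $\Lambda$ from right to left, minus the number of times it crosses from left to right.
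We write $\eta(e)$ for the crossing number of the edge $e$ directed from its up endpoint to its down endpoint.

\subsection{Colourings}
A \emph{colouring} is a map $\varphi$ from a set of edges to $\Z/3\Z$.
It is \emph{proper at} $v$ if the three edges at $v$ have distinct colours.
For $c\in\Z/3\Z$, put $J_c(c):=0$ and $J_c(c\pm1):=\pm1$.

\begin{Def}[Pictures]
\emph{Picture $c$} of a colouring $\varphi$ is obtained as follows.
Delete the edges of colour $c$.
Direct each remaining edge $e$ from up to down if $J_c(\varphi(e))=1$, and from down to up if $J_c(\varphi(e))=-1$.
\end{Def}

The colouring is proper at $v$ if and only if, in picture $c$, the vertex $v$ has one incoming and one outgoing edge.
Hence, for each $c$, proper colourings are in bijection with fully-packed configurations in which every curve is given a direction.

Suppose that $\varphi$ is proper at $v$, and read the three colours counterclockwise around $v$.
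Put $\sgn(v):=1$ if $v$ is up and each colour exceeds the previous one by $1$, or if $v$ is down and each colour exceeds the next one by $1$.
Put $\sgn(v):=-1$ otherwise.

\begin{Lem}\label{lem:sgn}
In each of the three pictures, the curve through $v$ turns left if and only if $\sgn(v)=1$.
\end{Lem}

\begin{proof}
The turn is to the left exactly when the incoming, deleted and outgoing edges appear in this order counterclockwise.
In picture $c$, their colours are $(c-1,c,c+1)$ if $v$ is up, and $(c+1,c,c-1)$ if $v$ is down.
\end{proof}

Thus $\prod_v\mu^{\sgn(v)}=\prod_\gamma\mu^{\turn(\gamma)}$, where $\gamma$ runs over the curves of any one picture.
A loop in the plane has $\turn=\pm6$, so its two directions together have the weight $\mu^6+\mu^{-6}=1$.

\subsection{Pockets}
For an arc $\gamma$, put $g(\gamma):=-1$ if it is a side arc and $g(\gamma):=0$ if it is a corner arc, and define
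\[
	\varepsilon(\gamma):=\prod_{\gamma'\colon P_{\gamma'}\supsetneq P_\gamma}g(\gamma').
\]

\begin{Lem}\label{lem:pockets}
Let $w\in\Omfp(V)$.
\begin{enumerate}[label=(\roman*)]
\item There are exactly $L$ arcs.
\item Any two pockets are nested or disjoint.
\item Two faces on $\partial T$ are joined by a path of constant spin if and only if they lie in the same pockets.
\item For every $z\in F$, we have $X(z)=\sum_\gamma\varepsilon(\gamma)\,u(\gamma)\,\1_{z\in P_\gamma}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) The set $V$ has $L$ more up vertices than down vertices.
Summing degrees over each of the two classes shows that $w$ contains $2L$ boundary edges.

(ii) The arcs are disjoint, so two pockets are nested, are disjoint, or together cover $T$.
The last case is impossible, since they contain at most two corners.

(iii) The clusters of constant spin correspond to the components of $T\setminus w$.
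Two points lie in the same component if and only if no curve of $w$ separates them, and a loop does not separate points of $\partial T$.

(iv) Let $P_\gamma$ be the largest pocket containing $z$.
If $\gamma$ is a corner arc, then $\varepsilon(\gamma)=1$ and $\varepsilon$ vanishes on the arcs with smaller pockets.
Otherwise, all the pockets containing $z$ belong to side arcs of the same side, and $\varepsilon$ alternates in sign along them, starting from $1$.
\end{proof}

\section{Input from the dimer model}\label{sec:dimers}

The results of this section are used only for Theorem~\ref{thm:plane}.
For faces $f$ and $g$, take as the cut $\Lambda$ a simple path in $\Tri$ from $f$ to $g$.
The height function of a fully-packed configuration $w$ is defined, up to an additive constant, by
\begin{equation}\label{eq:height}
	h(g)-h(f):=\sum_e\eta(e)\,\big(3\cdot\1_{e\notin w}-1\big).
\end{equation}
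The sum does not depend on the path.
Let $\Hexa_k$ be the quotient of $\Hexa$ by the translations by $k$ and $ke^{\pi i/3}$, and let $\cM_k$ be the set of fully-packed configurations on this torus.

\begin{Thm}[\cite{Ken97,She05,KOS06}]\label{thm:entropy}
The uniform measures on $\cM_k$ converge weakly to an ergodic non-frozen Gibbs measure $\Lper$, and $k^{-2}\log|\cM_k|$ converges to a limit $s_{\max}$.
The measure $\Lper$ is the only translation-invariant probability measure on fully-packed configurations whose entropy per face is at least $s_{\max}$.
\end{Thm}

That $s_{\max}$ is the maximal entropy, and is attained by $\Lper$, is shown in~\cite{Ken97}.
Uniqueness is the combination of three standard facts: the ergodic components of a maximiser are Gibbs measures of maximal entropy; an ergodic Gibbs measure is determined by its slope~\cite{She05}; and the entropy is a strictly concave function of the slope~\cite{CKP01,KOS06}.

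\begin{Thm}[\cite{Ken97}]\label{thm:variance}
Under $\Lper$, we have $\E[(h(n)-h(0))^2]=\frac{9}{\pi^2}\log n+O(1)$ as $n\to\infty$.
\end{Thm}

\begin{Thm}[Main theorem of~\cite{GR24}, for $\Lper$]\label{thm:GR}
Under $\Lper$, either almost surely every face is surrounded by infinitely many loops, or almost surely there is exactly one bi-infinite path.
\end{Thm}

If a bi-infinite path exists, then every loop around a face $f$ must cross a fixed segment from $f$ to this path, so there are finitely many such loops.
In the first alternative, therefore, there is no bi-infinite path.

The colourings on the torus lead to the probability measure $\tilde\PP_k$ on $\cM_k$ that is proportional to $2^{\mathrm{nc}(w)}$, where $\mathrm{nc}(w)$ is the number of non-contractible loops.

\begin{Lem}\label{lem:torus}
The measures $\tilde\PP_k$ converge weakly to $\Lper$.
\end{Lem}

\begin{proof}
The torus has $2k^2$ vertices and a non-contractible loop has at least $k$ of them, so $\mathrm{nc}\le2k$.
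Every configuration thus has probability at most $4^k/|\cM_k|$, and the entropy of $\tilde\PP_k$ is at least $\log|\cM_k|-k\log4$.
The torus is covered by $\lceil k/m\rceil^2$ translates of a block of $m\times m$ fundamental domains.
By subadditivity and translation invariance, any subsequential limit has entropy at least $m^2s_{\max}$ on such a block.
This holds for every $m$, and Theorem~\ref{thm:entropy} identifies the limit.
\end{proof}

\section{Structure of the proofs and easy implications}\label{sec:structure}

\subsection{Main lemmata}
Write $H(z):=\E_L[X(z)]$.
The first lemma is the core of the paper, and is proved in Section~\ref{sec:CR}.

\begin{Lem}[Cauchy--Riemann equations]\label{lem:CR}
Let $z_0,z_1,z_2$ be the corners, in counterclockwise order, of a unit triangle of $\Tri$ contained in $T$.
Then
\[
	H(z_0)+\tau H(z_1)+\tau^2H(z_2)=0.
\]
\end{Lem}

The second lemma is proved in Section~\ref{sec:plane}.

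\begin{Lem}\label{lem:nesting}
Under $\Lper$, for any distinct faces $f$ and $g$,
\begin{align}
	\E\big[2^{N_{f,g}/2}\,2^{-N_{g,f}}\big]&\le2,\label{eq:expmoment}\\
	\tfrac13\,\E\big[(h(f)-h(g))^2\big]&\le4\,\E[N_{f,g}+N_{g,f}]+4.\label{eq:varbound}
\end{align}
If almost surely there is no bi-infinite path, then~\eqref{eq:nesting} holds.
\end{Lem}

\subsection{Derivation of Theorems~\ref{thm:cardy} and~\ref{thm:affine}}
Define the integers $l$ and $r$ as follows.
The faces of $AB$ that lie in the pocket of a corner arc at $A$ are those with $x<l$, and the faces that lie in the pocket of a corner arc at $B$ are those with $x>r$.
Then $0\le l\le r\le L$.
The face $l$ lies in no pocket.
Indeed, this is clear if $l=0$.
If $l>0$, then a corner arc ends at $l-\frac12$, and it would have to cross any side arc whose pocket contains $l$.
In the same way, $r$ lies in no pocket, and $BC$ also contains a face that lies in no pocket.

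\begin{proof}[Proof of Theorem~\ref{thm:affine} assuming Lemma~\ref{lem:CR}]
On the corners of a unit triangle, $H$ can be written as $a+bz+b'\bar z$, and Lemma~\ref{lem:CR} says that $b'=0$.
Adjacent triangles share two corners, so they have the same $a$ and $b$.
Hence $H(z)=a+bz$ on all of $F$.

Let $p:=\PP_L(l=0)$ be the probability that $A$ lies in no pocket.
At each of the three corners, by symmetry, $H$ equals $1-p$ times the unit vector pointing from $O$ to this corner.
The corners are at distance $L/\sqrt3$ from $O$, whence
\begin{equation}\label{eq:H}
	H(z)=(1-p)\,\frac{\sqrt3}{L}\,(z-O).
\end{equation}

It remains to find $p$.
For $x\in\{0,\dots,L\}$, the value $X(x)$ is $\frac{-\sqrt3-i}2$ if $x<l$, is $\frac{\sqrt3-i}2$ if $x>r$, and is $0$ or $-i$ otherwise.
Since $O=\frac L2+\frac{iL}{2\sqrt3}$, the real and imaginary parts of~\eqref{eq:H} read
\begin{align}
	\PP_L(r<x)-\PP_L(l>x)&=(1-p)\Big(\frac{2x}L-1\Big),\label{eq:real}\\
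	\PP_L(r<x)+\PP_L(l>x)+2\,\PP_L(X(x)=-i)&=1-p.\label{eq:imag}
\end{align}
Adding the two at $x=1$ gives
\begin{equation}\label{eq:corner}
	\PP_L(r=0)+\PP_L(X(1)=-i)=\frac{1-p}L.
\end{equation}
The first event occurs exactly when a corner arc at $B$ ends at the point $\frac12$.
The second occurs exactly when a side arc ends at $\frac12$.
So the left-hand side of~\eqref{eq:corner} is the probability that $l=0$ and the boundary edge through $\frac12$ belongs to $w$.

Now consider the two boundary edges of the unit triangle at $A$.
At least one of them belongs to $w$, and if both do, then they form a corner arc at $A$.
Thus exactly one belongs to $w$ when $l=0$.
The reflection of $T$ that fixes $A$ exchanges the two edges and preserves the event $\{l=0\}$.
Hence~\eqref{eq:corner} becomes $p/2=(1-p)/L$, that is, $p=2/(L+2)$.
Substituting in~\eqref{eq:H} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cardy}]
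We count the signs for which a path of that sign joins $\{0,\dots,x\}$ to $BC$, using Lemma~\ref{lem:pockets}(iii).
\begin{itemize}
\item If $x<l$, then a corner arc at $A$ separates $\{0,\dots,x\}$ from $BC$, and there is no such sign.
\item If $l\le x\le r$, then $l$ is joined to $BC$.
No pocket that meets $\{0,\dots,x\}$ also meets $BC$.
Hence any face of $\{0,\dots,x\}$ joined to $BC$ lies in no pocket and has the spin of $l$.
There is exactly one such sign.
\item If $x>r$, then $r$ is joined to $BC$.
The face $r+1$ lies only in the pocket of the corner arc that ends at $r+\frac12$, and so does the face of this pocket next to the other end of the arc.
Hence $r+1$ is joined to $BC$ as well.
The spins of $r$ and $r+1$ differ, so both signs occur.
\end{itemize}
The number of signs is thus $\1_{l\le x}+\1_{r<x}$.
By the symmetry $\sigma\mapsto-\sigma$ and by~\eqref{eq:real} with $1-p=L/(L+2)$, the required probability equals
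\[
	\tfrac12\big(1-\PP_L(l>x)+\PP_L(r<x)\big)=\tfrac12\Big(1+\frac{2x-L}{L+2}\Big)=\frac{x+1}{L+2}.\qedhere
\]
\end{proof}

\begin{Rem}
Small cases can be checked by hand.
For $L=1,2,3$ there are $6$, $24$ and $130$ spin configurations.
The corner $A$ is joined to $BC$ by pluses in $2$, $6$ and $26$ of them, respectively.
For $L=3$, the set $\{0,1\}$ is joined to $BC$ by pluses in $52$ of them.
\end{Rem}

\subsection{Derivation of Theorem~\ref{thm:plane}}

\begin{proof}[Proof of Theorem~\ref{thm:plane} assuming Lemma~\ref{lem:nesting}]
Let $N_g$ be the total number of loops around $g$.
Suppose that the second alternative of Theorem~\ref{thm:GR} holds.
Then $N_g<\infty$ almost surely, so $\E[2^{-N_0}]>0$.

Let $M_m$ be the number of loops around $0$ that are contained in $B(m)$.
This is a bounded random variable.
For $g\notin B(m)$, we have $N_{0,g}\ge M_m$ and $N_{g,0}\le N_g$, so~\eqref{eq:expmoment} gives
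\[
	\E\big[2^{M_m/2}\,2^{-N_g}\big]\le2.
\]
Average over $g$ in a box whose size tends to infinity.
By the ergodic theorem, we obtain $\E[2^{M_m/2}]\,\E[2^{-N_0}]\le2$.
Letting $m\to\infty$ yields $\E[2^{N_0/2}]<\infty$, and in particular $\E[N_0]<\infty$.
By~\eqref{eq:varbound},
\[
	\E[(h(n)-h(0))^2]\le24\,\E[N_0]+12\qquad\text{for all }n,
\]
which contradicts Theorem~\ref{thm:variance}.

Hence the first alternative holds, and there is no bi-infinite path.
The remaining statements follow from the last part of Lemma~\ref{lem:nesting} and from Theorem~\ref{thm:variance}.
\end{proof}

\section{The Cauchy--Riemann lemma}\label{sec:CR}

In this section we prove Lemma~\ref{lem:CR}.
Let $o\in V$ be the centre of the unit triangle under consideration.

\subsection{The cut}
Take as the cut $\Lambda$ a straight segment from $o$ to a point of $AB$ strictly between $0$ and $\frac12$, chosen to contain no vertex of $\Hexa$ other than $o$.
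The point $o$ itself is not counted as a crossing.
Let $e_0,e_1,e_2$ be the edges at $o$, in counterclockwise order starting from $\Lambda$.
Let $z_j$ be the corner of the unit triangle opposite to $e_j$.
The statement of the lemma is invariant under cyclic relabelling, so we may use these labels.
Indices are read modulo $3$, and in exponents $j$ stands for its representative in $\{0,1,2\}$.
Note that $\Lambda$ starts between $e_2$ and $e_0$, that is, inside the face $z_1$.

We will consider colourings of $E_V$ that are proper at every vertex of $V\setminus\{o\}$.
We stop the curves of their pictures at $o$, and count no turn there.
Besides loops and arcs, a picture may then contain \emph{legs}, which join $o$ to $\partial T$, and a \emph{cap}, which joins $o$ to itself.
For an arc $\gamma$, put $\chi_\gamma(z):=1$ if $\gamma$ separates $z$ from $A$, and $\chi_\gamma(z):=0$ otherwise.
The following facts of planar topology are proved in Appendix~\ref{app:turning}.

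\begin{Lem}\label{lem:turning}
There is a number $t_0$, depending only on $o$ and $\Lambda$, such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item Let $\gamma$ be an arc avoiding $o$, directed from its first end to its second in the counterclockwise order starting at $A$.
If these ends lie on sides $s\le s'$, then $\turn(\gamma)=2(s'-s)-3$ and $\crs(\gamma)=-\chi_\gamma(o)$.
\item If a leg $\gamma$ leaves $o$ along $e_j$ and ends on side $s$, then $\turn(\gamma)=t_0+2s-2j+6\crs(\gamma)$.
\item If a cap $\gamma$ leaves $o$ along $e_j$ and returns along $e_{j+1}$, and $e_{j+2}$ belongs to a leg, then $\turn(\gamma)=5$ and $\crs(\gamma)=\1_{j=2}$.
\end{enumerate}
\end{Lem}

\subsection{The partition functions}
Let $s(e)$ be the side crossed by a boundary edge $e$.
For a colouring $\varphi$ as above, define
\[
	\wt(\varphi):=\prod_{v\in V\setminus\{o\}}\mu^{\sgn(v)}\ \prod_{e\in E_V}\tau^{\eta(e)J_0(\varphi(e))}\prod_{e\text{ boundary edge}}\mu^{4s(e)J_0(\varphi(e))}.
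\]
Let $c:=1$ if $o$ is down, and $c:=2$ if $o$ is up.
For $j\in\{0,1,2\}$, let $Y_j$ be the total weight of the colourings in which $e_j$ has colour $0$ and the other two edges at $o$ have colour $-c$.
By the definition of the pictures, for such a colouring:
\begin{itemize}
\item in picture $0$, the edge $e_j$ is deleted and the other two edges point away from $o$;
\item in picture $c$, the edge $e_j$ points away from $o$ and the other two point towards $o$.
\end{itemize}
We will compute
\[
	\mathcal Y:=Y_0+\mu^{-8}Y_1+\mu^{-16}Y_2
\]
in each of these two pictures.

For a directed curve $\gamma$ and an integer $a$, let
\[
	\omega_a(\gamma):=\mu^{\turn(\gamma)}\,\tau^{\crs(\gamma)}\,\mu^{a(s_{\mathrm{out}}-s_{\mathrm{in}})}.
\]
Here $s_{\mathrm{in}}$ and $s_{\mathrm{out}}$ are the sides on which $\gamma$ starts and ends, and each is replaced by $0$ if there is no such end on $\partial T$.
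Reversing $\gamma$ inverts $\omega_a(\gamma)$.
Since $\mu^6\tau=-1$, Lemma~\ref{lem:turning}(ii) shows that a leg leaving $o$ along $e_j$ and ending on side $s$ satisfies
\begin{equation}\label{eq:leg}
	\omega_a(\gamma)=(-1)^{\crs(\gamma)}\,\mu^{t_0-2j+(2+a)s}.
\end{equation}

\begin{Lem}\label{lem:weights}
We have $\wt(\varphi)=\prod_\gamma\omega_4(\gamma)$, where $\gamma$ runs over the curves of picture $0$.
We also have $\wt(\varphi)=K\prod_\gamma\omega_{-2}(\gamma)$, where $\gamma$ runs over the curves of picture $c$, and $K$ depends only on the set of edges of colour $c$.
\end{Lem}

\begin{proof}
The inner endpoint of a boundary edge $e$ is up.
So, in picture $b$, the value $J_b(\varphi(e))$ is $1$ if a curve leaves $T$ along $e$, and $-1$ if a curve enters along $e$.
Also, $\sum_e\eta(e)J_b(\varphi(e))$ is the sum of the crossing numbers of the curves in picture $b$.
With Lemma~\ref{lem:sgn}, this gives the first formula.

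For the second, note that $J_0\equiv J_c+c\pmod 3$.
Replacing $J_0$ by $J_c$ in the middle product of $\wt$ therefore changes it only by a constant factor.
Next, $4J_0+2J_c$ takes the same value on the two colours other than $c$: this value is $-2$ for $c=1$, and $2$ for $c=2$.
So replacing $4J_0$ by $-2J_c$ in the last product changes it only by a factor determined by the boundary edges of colour $c$.
\end{proof}

\subsection{Picture $c$: cancellation}

\begin{Lem}\label{lem:cancel}
We have $\mathcal Y=0$.
\end{Lem}

\begin{proof}
Fix the set of edges of colour $c$.
This fixes the curves of picture $c$, and it remains to sum over their directions.
The factor $K$ and the sums over the directions of the loops and arcs are the same for $Y_0$, $Y_1$ and $Y_2$, so we may ignore them.
All three edges at $o$ are present, which leaves two cases.

\smallskip
\emph{Case 1: there are three legs.}
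In $Y_j$, the leg along $e_j$ is directed away from $o$ and the other two towards $o$.
For $a=-2$, the right-hand side of~\eqref{eq:leg} does not depend on $s$, and its sign is unaffected by inversion.
Up to a factor independent of $j$, the contribution to $Y_j$ is thus
\[
	\mu^{-2j}\prod_{m\ne j}\mu^{2m}=\mu^{6-4j}.
\]
The contribution to $\mathcal Y$ is then proportional to $\sum_j\mu^{-12j}=1+\tau^{-1}+\tau^{-2}=0$.

\smallskip
\emph{Case 2: a cap joins $e_j$ to $e_{j+1}$, and $e_{j+2}$ belongs to a leg.}
The cap uses the only edge that points away from $o$.
So the leg is directed towards $o$ and gives a common factor, and nothing is contributed to $Y_{j+2}$.
By Lemma~\ref{lem:turning}(iii), one direction of the cap contributes $\mu^5\tau^{\1_{j=2}}$ to $Y_j$, and the other direction contributes the inverse of this number to $Y_{j+1}$.
For $j\in\{0,1\}$, the contribution to $\mathcal Y$ is proportional to
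\[
	\mu^{-8j}\big(\mu^5+\mu^{-8}\mu^{-5}\big)=\mu^{5-8j}\big(1+\mu^{-18}\big)=0.
\]
For $j=2$, it is proportional to $\mu^{-16}\mu^{17}+\mu^{-17}=\mu\,(1+\mu^{-18})=0$.
\end{proof}

\subsection{Picture $0$: the observable}

\begin{Lem}\label{lem:identify}
The sum $\mathcal Y$ is a non-zero multiple of $H(z_0)+\tau H(z_1)+\tau^2H(z_2)$.
\end{Lem}

\begin{proof}
In picture $0$, the two edges at $o$ both point away from $o$, so they belong to two legs rather than to a cap.
Joining the legs at $o$ and forgetting all directions gives a configuration $w\in\Omfp(V)$ in which $e_j\notin w$ and $o$ lies on an arc, which we call $\gamma$.
Conversely, the colourings counted by $Y_j$ are obtained from such configurations by directing the loops and the other $L-1$ arcs arbitrarily.
We fix $w$ and sum over these directions.

\smallskip
\emph{Loops.}
No loop surrounds $o$, since $o$ is joined to $\partial T$.
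So every loop has crossing number $0$ and contributes $\mu^6+\mu^{-6}=1$.

\smallskip
\emph{The other arcs.}
Let $\gamma'\ne\gamma$ be an arc whose ends lie on sides with numbers differing by $d\ge0$, and write $\chi:=\chi_{\gamma'}(o)$.
By Lemma~\ref{lem:turning}(i), its two directions have the weights $\mu^{\pm(6d-3-12\chi)}$.
Their sum is $2\cos\frac{\pi}{6}(2d-1-4\chi)$, which takes the following values:
\[
	\begin{array}{c|ccc}
		&d=0&d=1&d=2\\\hline
		\chi=0&\sqrt3&\sqrt3&0\\
		\chi=1&-\sqrt3&0&\sqrt3
	\end{array}
\]
The arcs with $d=0$ are the side arcs, those with $d=1$ are the corner arcs at $B$ or $C$, and those with $d=2$ are the corner arcs at $A$.
We have $o\in P_{\gamma'}$ exactly when $\chi=1$ in the first two cases, and exactly when $\chi=0$ in the third.
So $\gamma'$ contributes $\sqrt3\,g(\gamma')$ if $o\in P_{\gamma'}$, and $\sqrt3$ otherwise.
Moreover, $o\in P_{\gamma'}$ is equivalent to $P_\gamma\subsetneq P_{\gamma'}$.
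Together, these arcs contribute $3^{(L-1)/2}\,\varepsilon(\gamma)$.

\smallskip
\emph{The two legs.}
Let $s$ and $s'$ be the sides on which $\gamma$ ends.
The indices of the two edges of $\gamma$ at $o$ add up to $3-j$.
By~\eqref{eq:leg} with $a=4$, the legs contribute
\[
	\mu^{2t_0-6+2j}\,\mu^{6(s+s')}\,(-1)^{n},
\]
where $n$ is the number of times they cross $\Lambda$.
The cut starts inside the face $z_1$ and ends on the same side of $\gamma$ as $A$, so $(-1)^n=(-1)^{\chi_\gamma(z_1)}$.
As $e_j\notin w$, the arc $\gamma$ separates $z_j$ from $z_{j+1}$ and $z_{j+2}$.
Treating $j=1$ and $j\in\{0,2\}$ separately, we find in both cases that
\[
	(-1)^j(-1)^{\chi_\gamma(z_1)}=2\chi_\gamma(z_j)-1=\chi_\gamma(z_j)-\chi_\gamma(z_{j+1}).
\]
Since $\mu^{-8j}\mu^{2j}=(-\tau)^j$, the contribution of $w$ to $\mathcal Y$ equals
\begin{equation}\label{eq:contribution}
	3^{(L-1)/2}\mu^{2t_0-6}\cdot\tau^j\,\varepsilon(\gamma)\,e^{\pi i(s+s')/3}\,\big(\chi_\gamma(z_j)-\chi_\gamma(z_{j+1})\big).
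\end{equation}

\smallskip
\emph{Identification.}
The six types of arcs give the following values:
\[
	\begin{array}{c|cccccc}
		\{s,s'\}&\{0,0\}&\{1,1\}&\{2,2\}&\{0,1\}&\{1,2\}&\{0,2\}\\\hline
		e^{\pi i(s+s')/3}&1&\tau&\tau^2&e^{\pi i/3}&-1&\tau\\
		u(\gamma)&-i&e^{\pi i/6}&e^{5\pi i/6}&e^{-\pi i/6}&i&e^{-5\pi i/6}
	\end{array}
\]
In the first five columns, $e^{\pi i(s+s')/3}=i\,u(\gamma)$ and $\chi_\gamma=\1_{P_\gamma}$.
In the last column, $e^{\pi i(s+s')/3}=-i\,u(\gamma)$ and $\chi_\gamma=1-\1_{P_\gamma}$.
No arc other than $\gamma$ separates any two of $z_0,z_1,z_2$.
By Lemma~\ref{lem:pockets}(iv), we therefore have in all cases
\[
	\varepsilon(\gamma)\,e^{\pi i(s+s')/3}\,\big(\chi_\gamma(z_j)-\chi_\gamma(z_{j+1})\big)=i\,\big(X(z_j)-X(z_{j+1})\big).
\]
Since $X(z_{j+1})=X(z_{j+2})$ and $1+\tau+\tau^2=0$, we also have
\[
	\tau^j\big(X(z_j)-X(z_{j+1})\big)=X(z_0)+\tau X(z_1)+\tau^2X(z_2).
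\]
Hence~\eqref{eq:contribution} is a fixed non-zero constant times this last sum.
If $o$ lies on a loop of $w$, then $w$ does not contribute to $\mathcal Y$, and the sum vanishes too, because $X(z_0)=X(z_1)=X(z_2)$.
Summing over $w\in\Omfp(V)$ completes the proof.
\end{proof}

Lemmata~\ref{lem:cancel} and~\ref{lem:identify} together prove Lemma~\ref{lem:CR}.

\begin{Rem}
The boundary phases in $\wt$ are chosen so that, in picture $c$, they compensate the turning of $\partial T$.
In picture $0$ they then produce the cosines of the first table above.
These take only the values $0$ and $\pm\sqrt3$ because the angles of $T$ are $\pi/3$.
This is where the shape of the domain is used.
\end{Rem}

\section{End of the proof: the nesting lemma}\label{sec:plane}

\begin{proof}[Proof of Lemma~\ref{lem:nesting}]
Take as the cut $\Lambda$ a simple path in $\Tri$ from $f$ to $g$, of length $|\Lambda|$, and regard it as drawn on $\Hexa_k$ for large $k$.
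Let $\Delta$ denote the right-hand side of~\eqref{eq:height}.

\medskip
\emph{Step 1: an identity on the torus.}
Direct every contractible loop $\ell$ counterclockwise and every other loop arbitrarily, and put $c_\ell:=\crs(\ell)$.
Then $\sum_\ell|c_\ell|\le|\Lambda|$.
For a contractible loop, $c_\ell$ equals $1$ if it surrounds $f$ but not $g$, equals $-1$ if it surrounds $g$ but not $f$, and equals $0$ otherwise.
For real $t$, define
\[
	W(t):=\prod_{\ell\text{ contractible}}2\cos\Big(\frac\pi3+tc_\ell\Big)\prod_{\ell\text{ non-contractible}}\cos(tc_\ell).
\]
We claim that
\begin{equation}\label{eq:rotation}
	\tilde\E_k[W(t)]=\tilde\E_k\big[W(-t/2)\,e^{-it\Delta/2}\big].
\end{equation}

To see this, give a proper colouring $\varphi$ of $\Hexa_k$ the weight $\prod_v\mu^{\sgn(v)}$, and let $I_b:=\sum_e\eta(e)J_b(\varphi(e))$.
The map $\varphi\mapsto\varphi+1$ preserves the weight, and $I_1(\varphi+1)=I_0(\varphi)$.
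So $e^{itI_0}$ and $e^{itI_1}$ have the same weighted sum.
Inspecting the three colours shows that $2J_1+J_0$ equals $-2$ on colour $0$ and equals $1$ on the other two.
Hence $I_1=-\frac12I_0-\frac12\Delta$, where $\Delta$ is computed in picture $0$.

Now evaluate both sums in picture $0$, using Lemma~\ref{lem:sgn}.
A simple non-contractible loop on a flat torus has $\turn=0$.
For a fixed $w\in\cM_k$, the weighted sum of $e^{itI_0}$ over the directions of its loops is thus $2^{\mathrm{nc}(w)}W(t)$.
This proves~\eqref{eq:rotation}.

Let $S$ be the sum of $c_\ell$ over the contractible loops, and let
\[
	Q:=4\sum_{\ell\text{ contractible}}c_\ell^2-3S^2+\sum_{\ell\text{ non-contractible}}c_\ell^2.
\]
Since $\log\big(2\cos(\frac\pi3+y)\big)=-\sqrt3\,y-2y^2+O(y^3)$, we have $W(t)=1-\sqrt3\,St-\frac12Qt^2+O(t^3)$.
Comparing the real parts of the coefficients of $t^2$ in~\eqref{eq:rotation} gives $\frac12\tilde\E_k[Q]=\frac18\tilde\E_k[Q]+\frac18\tilde\E_k[\Delta^2]$, that is,
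\begin{equation}\label{eq:second}
	\tilde\E_k[Q]=\tfrac13\,\tilde\E_k[\Delta^2].
\end{equation}

\medskip
\emph{Step 2: large loops.}
Let $G_R$ be the following event, which depends only on the edges in $B(R)$.
Every edge of $w$ that crosses $\Lambda$ lies either on a loop contained in $B(R)$, or on one single path of $w$ that is contained in $B(R)$ and has crossing number $0$ or $\pm1$.

By Theorem~\ref{thm:GR}, there is $\Lper$-almost surely at most one bi-infinite path.
Such a path crosses $\Lambda$ finitely many times.
It splits the plane in two, so its crossing number is $0$ or $\pm1$.
Hence $\Lper(G_R)\to1$ as $R\to\infty$, and Lemma~\ref{lem:torus} gives
\begin{equation}\label{eq:GR}
	\lim_{R\to\infty}\lim_{k\to\infty}\tilde\PP_k(G_R)=1.
\end{equation}
On the torus, $G_R$ implies that at most one loop meeting $\Lambda$ is not contained in $B(R)$, and that this loop has $|c_\ell|\le1$.

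Let $N^R_{f,g}$ be the number of loops contained in $B(R)$ that surround $f$ but not $g$.
This is a local variable, and in the plane it increases to $N_{f,g}$ as $R\to\infty$.
The variables $W(t)$, $Q$, $\Delta$, $N^R_{f,g}$ and $N^R_{g,f}$ are all bounded in terms of $|\Lambda|$ only.
By~\eqref{eq:GR}, the complement of $G_R$ is therefore negligible in each expectation below, when $k\to\infty$ and then $R\to\infty$.

On $G_R$, we have $Q\le4(N^R_{f,g}+N^R_{g,f}+1)$.
Taking the two limits in~\eqref{eq:second} gives~\eqref{eq:varbound}.
If almost surely there is no bi-infinite path, then~\eqref{eq:GR} also holds for the smaller event that all loops meeting $\Lambda$ lie in $B(R)$.
On this event,
\[
	Q=4(N^R_{f,g}+N^R_{g,f})-3(N^R_{f,g}-N^R_{g,f})^2,
\]
and the same limits give~\eqref{eq:nesting}.

\medskip
\emph{Step 3: the exponential moment.}
For $|t|\le\pi/6$, let $\Phi(t):=\limsup_k\tilde\E_k|W(t)|$.
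For such $t$, we have $W(t)\ge0$ on $G_R$.
By~\eqref{eq:GR} and then~\eqref{eq:rotation},
\[
	\Phi(t)=\limsup_k\tilde\E_k[W(t)]\le\Phi(-t/2).
\]
On the other hand, $|2\cos(\frac\pi3+y)|\le1+2|y|$, so that $\Phi(t)\le e^{2|t||\Lambda|}$.
Iterating the previous inequality shows that $\Phi(t)\le1$.

Now take $t=-\pi/12$.
A contractible loop contributes the factor $\sqrt2$ to $W(t)$ if $c_\ell=1$, and the factor $2\cos\frac{5\pi}{12}>\frac12$ if $c_\ell=-1$.
A non-contractible loop with $|c_\ell|\le1$ also contributes more than $\frac12$.
Hence, on $G_R$,
\[
	W(-\pi/12)\ge\tfrac12\cdot2^{N^R_{f,g}/2}\,2^{-N^R_{g,f}}.
\]
Taking expectations and then the two limits gives~\eqref{eq:expmoment}.
\end{proof}

\appendix

\section{Turning numbers}\label{app:turning}

\begin{proof}[Proof of Lemma~\ref{lem:turning}]
Every turn on $\Hexa$ is by the angle $\pm\pi/3$, so the total rotation of a curve $\gamma$ is $\frac\pi3\turn(\gamma)$.
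We use that a simple closed curve has total rotation $2\pi$ if it runs counterclockwise, and $-2\pi$ otherwise.

\smallskip
(i) Close up $\gamma$ by following $\partial T$ clockwise from its second end to its first.
The result is a clockwise simple closed curve, which encloses the part of $T$ not containing $A$.
The two junctions contribute $-\pi/2$ each to its rotation, and the $s'-s$ corners contribute $-2\pi/3$ each.
The rotation of $\gamma$ is thus $-\pi+2\pi(s'-s)/3$, as claimed.
The added part avoids $\Lambda$.
So $\crs(\gamma)$ is the winding number of the closed curve around $o$, which is $-\chi_\gamma(o)$.

\smallskip
(ii) Let $\theta$ be a continuous determination of $\arg(z-o)$ on $T\setminus\Lambda$.
Since $T$ is convex, we can choose it so that $|\theta(y)-\nu_s|<\pi/2$ whenever a boundary edge meets side $s$ at $y$.
On $e_j$, it takes a constant value $\theta_j=\theta_0+2\pi j/3$.

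We follow Hopf's chord argument~\cite{Hop35}.
Parametrise $\gamma$ by $[0,1]$, with $\gamma(0)=o$ and $\gamma(1)=y\in\partial T$.
As $\gamma$ is simple, the argument of $\gamma(b)-\gamma(a)$ has a continuous determination on $\{0\le a<b\le1\}$.
The rotation of $\gamma$ is the variation of this argument along a line close to the diagonal.
It therefore equals the variation along $a=0$ followed by the variation along $b=1$.
The first of these is $\theta(y)-\theta_j+2\pi\crs(\gamma)$.
For the second, the vector $y-\gamma(a)$ always makes an acute angle with the outward normal, and it ends up parallel to this normal.
So the second variation is $\nu_s-\theta(y)$.
Altogether,
\[
	\tfrac\pi3\turn(\gamma)=\nu_s-\theta_j+2\pi\crs(\gamma),
\]
which is the claim with $t_0:=\frac3\pi(\nu_0-\theta_0)$.

\smallskip
(iii) The cap and the point $o$ form a simple closed curve.
The leg along $e_{j+2}$ reaches $\partial T$, so it lies outside this curve.
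Near $o$, the interior is thus the sector of angle $2\pi/3$ from $e_j$ to $e_{j+1}$, which lies to the left of $\gamma$.
Hence the curve runs counterclockwise and turns left at $o$, which leaves $\turn(\gamma)=6-1=5$.
The cut $\Lambda$ ends outside the curve, and it starts inside exactly when $j=2$.
This gives $\crs(\gamma)=\1_{j=2}$.
\end{proof}

\end{document}
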